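\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\LL{{\mathcal L}}
\def\cc{{\mathfrak c}}
\def\le{\leqslant}
\def\ge{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Prime points on singular cubic hypersurfaces]
{A local-global principle for prime points\\ on singular cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be an integral cubic form in sufficiently many essential variables, and suppose that no rational hyperplane section of $C=0$ is a union of linear spaces. We prove that the zeros of $C$ with prime coordinates are Zariski dense if and only if the natural local conditions hold. No bound on the singular locus is assumed. In particular the principle holds for all factorial cubic hypersurfaces in many essential variables, and for all those whose singular locus has codimension at least $5$. The number $5$ is best possible.
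\end{abstract}

\subjclass[2020]{11P32, 11D25, 11P55, 11B30}
\keywords{Cubic hypersurface; prime solution; local-global principle; Zariski density.}

\maketitle

\section{Introduction}

\subsection{The result}
Let $C\in\Z[x_1,\dots,x_n]$ be a cubic form and let $X$ be the affine hypersurface $C=0$. Call a vector \emph{prime} if all its coordinates are prime numbers. We ask when the prime points are Zariski dense in $X$. The natural local condition is the following.

\medskip\noindent
{\sc Condition (L).} \textit{The form $C$ has a non-singular zero in $(0,1)^n$, and a non-singular zero in $(\Z_p^\times)^n$ for every prime $p$.}
\medskip

The \emph{order} of $C$, or its number of essential variables, is the least number of linear forms in terms of which $C$ can be written. It does not change under field extension. We call $C$ \emph{exceptional} if
\begin{equation}\label{exc}
C=L_0Q+L_1L_2L_3,
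\end{equation}
where $L_0\ne0$ is a rational linear form, $Q$ is a complex quadratic form, and $L_1,L_2,L_3$ are complex linear forms, possibly zero. We write $|\cdot|$ for the maximum norm.

\begin{theorem}\label{thm1}
There is an absolute constant $n_0$ with the following property. Let $C$ be a non-exceptional integral cubic form of order at least $n_0$. Then the prime points are Zariski dense in $X$ if and only if {\rm(L)} holds.

Moreover, if {\rm(L)} holds, $\xi\in(0,1)^n$ is a non-singular zero of $C$ and $\varepsilon>0$, then for every sufficiently large $B$ there is a prime zero $x$ of $C$ with $|x-B\xi|<\varepsilon B$.
\end{theorem}

Let $\cc(C)$ be the codimension in $\C^n$ of the singular locus $\nabla C=0$. The form \eqref{exc} is singular along $L_0=Q=L_1=L_2=0$, so it has $\cc(C)\le4$. Its coordinate ring $\C[x]/(C)$ is not factorial: if this ring is a domain, then the irreducible element $L_0$ divides $L_1L_2L_3$ but none of the three factors. This gives the following.

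\begin{corollary}\label{cor}
Let $C$ have order at least $n_0$. Suppose that $\cc(C)\ge5$, or that $\C[x]/(C)$ is a unique factorization domain. Then the prime points are Zariski dense in $X$ if and only if {\rm(L)} holds.
\end{corollary}

The constant $n_0$ is computable but very large. We do not obtain an asymptotic formula, and we do not decide which exceptional forms have dense prime zeros.

\subsection{Equations in prime variables}
Linear systems of finite complexity are covered by the work of Green, Tao and Ziegler; see \cite{GT1}. Quadratic forms of large rank were treated by Liu \cite{Liu}, Zhao \cite{Zh} and Green \cite{Gr}. The first general theorem in higher degree is that of Cook and Magyar \cite{CM}, who require the singular locus to have very large codimension. Yamagishi \cite{Y1,Y2} reduced this codimension to a quantity exponential in the degree; for cubic forms the bound in \cite{Y2} is about $1.2\cdot10^6$. Liu and Zhao \cite{LZ} treat non-singular cubic forms in at least $9216$ variables.

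For a quadratic form, the order equals the codimension of the singular locus. For a cubic form it can be much larger. A form $L_1Q_1+\dots+L_hQ_h$ has $\cc\le2h$, however many variables occur in it, and for small $h$ none of the results above applies. These forms are the subject of this paper. Their integer zeros have been studied with fibration methods by Kumaraswamy and Rome \cite{KR}.

\subsection{Codimension four is not enough}
Let $n\ge11$ be coprime to $6$, and put
\begin{equation}\label{example}
C=x_1(x_1^2+\dots+x_n^2)-x_2x_3x_4 .
\end{equation}
Its partial derivatives are linearly independent, so it has order $n$. At a singular point either $x_5=\dots=x_n=0$, or else $x_1$, $\sum x_j^2$ and two of $x_2,x_3,x_4$ vanish. Hence $\cc(C)=4$.

Condition (L) holds. Over $\R$, take $x_2=\dots=x_n=\frac12$ and solve for $x_1$. Modulo $2$ and $3$, take $x_1=n$ and all other coordinates equal to $1$. Modulo $p\ge5$, take $x_1=\dots=x_4=1$ and write $-3$ as a sum of $n-4$ non-zero squares, using the Cauchy--Davenport theorem. All these zeros are non-singular, so Hensel's lemma applies.

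However, $C$ has no prime zero. At such a zero $x_1$ divides $x_2x_3x_4$, say $x_1=x_2$. Then $\sum x_j^2=x_3x_4$, which is impossible. Thus the number $5$ in Corollary~\ref{cor} cannot be lowered, and the exceptional forms cannot all be admitted in Theorem~\ref{thm1}.

\subsection{Zariski density and unique factorization}
Bourgain, Gamburd and Sarnak \cite{BGS} proposed Zariski density as the right way to formulate local-global questions about prime points. Their conjecture concerns orbits of groups, and is stated in a setting where the coordinate ring has unique factorization. Corollary~\ref{cor} establishes the corresponding statement for cubic hypersurfaces of large order. In \eqref{example}, it is the failure of unique factorization that obstructs prime points.

\subsection{Outline of the proof of Theorem~\ref{thm1}}
When $\cc(C)$ is large we quote \cite{Y2}. Otherwise we show in \S\ref{sec2} that
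$$
C=y_1(v)Q_1(x)+\dots+y_r(v)Q_r(x)+G(v),
$$
where $r\ge1$, the vector $v$ consists of boundedly many linear forms in $x$, the $y_i$ are linear, and the $Q_i$ span a pencil of large rank. In \S\ref{sec3} we show that the values $u_i=Q_i(x)$ may be treated as free integer variables. It remains to solve $\sum y_i(v)u_i+G(v)=0$ with $v$ prime. This is easy when $r\ge2$. When $r=1$ we need a prime vector $v$ for which $y_1(v)$ divides $G(v)$. The modulus is as large as the variables, and this is the main difficulty.

Let $S$ be a finite set of primes. A set of prime vectors in $\Z^k$ is \emph{$S$-dense} if the following holds. For all $a\in(0,\infty)^k$ and $\eta>0$, all $M$ composed of primes in $S$, all $b\in\Z^k$ with coordinates coprime to $M$, and all sufficiently large $B$, the set contains a vector $v$ with
\begin{equation}\label{window}
|v-Ba|<\eta B,\qquad v\equiv b\pmod M.
\end{equation}

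\begin{theorem}\label{thm2}
Let $y=c_1v_1+\dots+c_kv_k$ be a non-zero integral linear form. Let $F$ be an integral form whose restriction to the hyperplane $y=0$ is absolutely irreducible of degree at least $2$. Suppose that $S$ contains all primes up to $2k$ and all prime factors of the non-zero $c_j$. Then the prime vectors $v$ such that $y(v)$ divides $F(v)$ in $\Z[1/S]$ are $S$-dense.
\end{theorem}

The proof occupies \S\S\ref{sec4}--\ref{sec5}. If $y$ involves one or two variables, we make $y(v)$ a constant times a prime $p$ and work in $\F_p$. There homogeneity gives control by multiplicative characters, except for equations of binomial or Fermat type, which we solve directly. If $y$ involves more variables, we make $y(v)$ a constant times $\ell^2p$, where $\ell$ is a prime of size $(\log B)^A$. The solutions modulo $\ell^2$ contain translates of tangent planes, and along these the problem becomes linear. Theorem~\ref{thm1} is deduced in \S\ref{sec6}.

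Throughout, $B$ is large, $\LL=\log B$ and $e(z)=e^{2\pi iz}$. We write $\|\cdot\|$ for the distance to the nearest integer vector and $\E$ for an average. We put $\theta(x)=\log x$ if $x$ is prime and $\theta(x)=0$ otherwise. Implied constants may depend on all the fixed data, but not on $B$.

\section{Cubic forms with a large singular locus}\label{sec2}

The arguments of this section are of the regularization type used in \cite{Sc,CM,AH}. The distinction between quadratic forms of small and of large off-diagonal rank is familiar from \cite{Zh}.

\subsection{A rational linear space}
Bounds of the following kind are known; compare \cite{KLP}. The first step of the proof also appears in \cite{SC}.

\begin{lemma}\label{lem:h}
If $\cc(C)\le K_0$, then $C$ vanishes on a rational linear space whose codimension is bounded in terms of $K_0$.
\end{lemma}

\begin{proof}
Let $a$ be a smooth $\overline\Q$-point of a component of the singular locus of codimension at most $K_0$. For every point $z$ of this component,
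$$
C(z-a)=C(z)-a\cdot\nabla C(z)+z\cdot\nabla C(a)-C(a)=0.
$$
Letting $z$ tend to $a$ along arcs, we see that $C$ vanishes on the tangent space at $a$. So over $\overline\Q$ we can write
$$
C=y_1Q_1+\dots+y_rQ_r+G,
$$
with $r\le K_0$ independent linear forms $y_i$ and with $G$ of order at most $m$, where at first $m=0$.

Suppose that some non-trivial combination of the $Q_i$ has rank at most $4K_0+2m$. After a change of basis it is $Q_r$, and we absorb $y_rQ_r$ into $G$. This replaces $(r,m)$ by $(r-1,3m+4K_0+1)$. After at most $K_0$ steps no such combination remains, and $m$ is bounded.

The span $Y$ of the $y_i$ is now defined over $\Q$. Otherwise there is a vector $z$ annihilated by a Galois conjugate of $Y$ but not by $Y$. The conjugate decomposition shows that $z\cdot\nabla C$ has rank at most $2r+m$. The original decomposition then shows that $\sum y_i(z)Q_i$ has rank at most $4r+2m$, a contradiction.

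Finally, the restriction of $C$ to the rational space $Y=0$ has order at most $m$. It therefore vanishes on a rational subspace of codimension at most $m$.
\end{proof}

\subsection{A normal form}
For a set $I$ of indices we write $x_I=(x_j)_{j\in I}$.

\begin{proposition}\label{prop:form}
Given positive integers $K_0$ and $c$, there is $n_0$ with the following property. Suppose that $C$ has order at least $n_0$ and $\cc(C)\le K_0$. Then there are partitions $\{1,\dots,n\}=I\sqcup J$ and $J=J_1\sqcup J_2$, and integers $r\ge1$, $0\le r'\le r$, $t\ge0$ and $R\ge c(r+t)^3$, such that a positive multiple of $C$ equals
\begin{equation}\label{form}
\sum_{i=1}^r y_i(v)Q_i(x)+G(v),\qquad v=\big(x_I,w_1(x_J),\dots,w_t(x_J)\big).
\end{equation}
Here all forms are integral, the $w_i$ are linear, and the $Q_i$ are quadratic. The $y_i$ are independent linear forms and $G$ is a cubic form, all in $k=|I|+t$ variables. Moreover:
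\begin{enumerate}
\item[(a)] every non-trivial combination of the $w_i$ involves at least $R$ variables;
\item[(b)] $Q_1,\dots,Q_{r'}$ are diagonal, and every non-trivial combination of them involves at least $R$ of the variables $x_J$;
\item[(c)] if $A_i$ is the matrix of coefficients of $x_jx_l$ $(j\in J_1,\ l\in J_2)$ in $Q_i$, then every non-trivial combination of $A_{r'+1},\dots,A_r$ has rank at least $R$.
\end{enumerate}
The combinations may have complex coefficients.
\end{proposition}

\begin{proof}
The \emph{off-diagonal rank} of a quadratic form with symmetric matrix $A$ is the largest size of an invertible submatrix $A[T,T']$ with $T\cap T'=\varnothing$. Suppose it is at most $\rho$, and take $T,T'$ of maximal size. For distinct $i,j\notin T\cup T'$, maximality gives
$$
A_{ij}=A[i,T']\,A[T,T']^{-1}A[T,j].
$$
The right side defines a matrix of rank at most $\rho$. Symmetrizing it, and correcting the rows and columns in $T\cup T'$, we see that the form is a diagonal form plus a form of rank at most $6\rho$.

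We consider rational decompositions $C=\sum_{i\le r}y_iQ_i+G$ in which $Q_1,\dots,Q_{r'}$ are diagonal. Each comes with a space $U$ of linear forms in $x$, such that the $y_i$ are independent elements of $U$ and $G\in\operatorname{Sym}^3U$. Lemma~\ref{lem:h} provides one with $r'=0$, $G=0$ and $\dim U=r$ bounded. Put
$$
m=\dim U,\qquad R=8cm^3,\qquad \sigma=mR,\qquad \rho=4m^2\sigma.
$$
We repeat the following two moves for as long as possible, updating these numbers each time.

Suppose that a non-trivial rational combination of $Q_{r'+1},\dots,Q_r$ has off-diagonal rank less than $\rho$. After a change of basis it is $Q_{r'+1}$. We make it diagonal by moving $y_{r'+1}$ times a form of rank at most $6\rho$ into $G$, and we increase $r'$ by one.

Suppose that a non-trivial rational combination of $Q_1,\dots,Q_{r'}$ involves fewer than $\rho$ variables. After a change of basis it is $Q_1$. We move $y_1Q_1$ into $G$, which lowers both $r$ and $r'$ by one.

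Each move lowers $2r-r'$ by one and requires increasing $m$ by at most $6\rho$. So the process stops with $m$ bounded in terms of $K_0$ and $c$. If $r=0$ then $C$ has order at most $m$. Hence $r\ge1$ when $n_0$ is large.

Start with $I=\varnothing$. If the restriction of $U$ to $x_I=0$ contains a non-zero form in fewer than $R$ variables, add their indices to $I$. The dimension of the restriction drops each time, so we end with $|I|\le\sigma$. Let $w_1,\dots,w_t$ be an integral basis of the restriction. Every element of $U$ is then a linear form in $v$, and $r,t\le m$. Properties (a) and (b) hold for rational combinations, and hence for complex ones by linear algebra.

For (c), start with $J_1=J_2=\varnothing$ and write $A(\lambda)=\sum_{i>r'}\lambda_iA_i$. Let $W$ be the span of the rational $\lambda$ with $\operatorname{rank}A(\lambda)<\sigma$. Every $\lambda\in W$ has $\operatorname{rank}A(\lambda)<m\sigma$. If $W$ contains some $\lambda\ne0$, we add $m\sigma$ unused indices of $J$ to each of $J_1$ and $J_2$, chosen so that $\operatorname{rank}A(\lambda)\ge m\sigma$. This makes $W$ strictly smaller, so it happens at most $m$ times. The choice is possible because at most $\sigma+2m^2\sigma\le\rho-m\sigma$ indices are ever unavailable. Once $W=0$, we put the remaining indices of $J$ into $J_1$.

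If some complex $\lambda\ne0$ had $\operatorname{rank}A(\lambda)<R$, then so would an algebraic one. The span of its conjugates contains a non-zero rational vector, which is a combination of at most $m$ conjugates. The rank for this vector is less than $mR=\sigma$, contradicting $W=0$. It remains to clear denominators.
\end{proof}

\section{Prime points in the fibres}\label{sec3}

We keep the notation of Proposition~\ref{prop:form}. The absolute constant $c$ will be fixed in the proof of Lemma~\ref{lem:weyl}. Put
$$
N=|J|,\qquad Q=(Q_1,\dots,Q_r),\qquad w=(w_1,\dots,w_t).
$$
Call $x$ \emph{regular} if the Jacobian matrix of $(Q,w)$ with respect to $x_J$ has rank $r+t$ at $x$. For $\lambda\ne0$, the Hessian of $\lambda\cdot Q$ in the variables $x_J$ has rank at least $R$, by (b) and (c). Hence the non-regular points form a variety of codimension at least $R-r-t\ge2$.

\begin{proposition}\label{prop:fibre}
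There is a finite set $S_0$ of primes with the following property. Let $\xi_\infty\in(0,1)^n$ and $\xi_p\in(\Z_p^\times)^n$ $(p\in S_0)$ be regular, and let $\varepsilon>0$. Let $(v,u)\in\Z^k\times\Z^r$ depend on $B$, and suppose that as $B\to\infty$
\begin{equation}\label{limits}
(v/B,u/B^2)\to\big(v(\xi_\infty),Q(\xi_\infty)\big),\qquad (v,u)\to\big(v(\xi_p),Q(\xi_p)\big)
\end{equation}
in $\R^{k+r}$ and in $\Z_p^{k+r}$ $(p\in S_0)$ respectively. Then for all large $B$ there is $x\in\Z^n$ with $x_J$ prime, $v(x)=v$, $Q(x)=u$ and $|x-B\xi_\infty|<\varepsilon B$.
\end{proposition}

We use the circle method in the manner of Birch \cite{Bi}. Results of this kind for a fixed system are in \cite{CM}, but we need uniformity in $x_I$.

\subsection{Exponential sums}
The first lemma is a form of Vinogradov's estimate.

\begin{lemma}\label{lem:vino}
Let $K\ge\LL$ and let $\mathcal P\subset[1,B]$ be an arithmetic progression. Suppose that $|\sum_{x\in\mathcal P}\theta(x)e(\gamma x^2+\kappa x)|\ge B/K$. Then there is a positive integer $q\ll K^{O(1)}$ such that
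$$
\|q\gamma\|\ll K^{O(1)}B^{-2},\qquad \|q\kappa\|\ll K^{O(1)}B^{-1}.
$$
All constants are absolute.
\end{lemma}

\begin{proof}
We use Weyl's inequality in the following form, which is the case of the circle in \cite[Theorem 8.6 and erratum]{GT2}. Let $\phi=\sum\alpha_{\mathbf i}\mathbf n^{\mathbf i}$ have bounded degree and boundedly many variables. Suppose that the mean of $e(\phi)$ over $\prod[1,N_j]$ has modulus at least $\delta$, where $0<\delta<\frac12$. Then either some $N_j\ll\delta^{-O(1)}$, or there is $q\ll\delta^{-O(1)}$ with $\|q\alpha_{\mathbf i}\|\ll\delta^{-O(1)}\prod N_j^{-i_j}$ for all $\mathbf i\ne0$.

We may assume that $K$ is at most a small power of $B$, since otherwise $q=1$ will do. The common difference of $\mathcal P$ is $O(K^2)$. Detecting the congruence by additive characters, we may assume that $\mathcal P$ is an interval. We may also replace $\theta$ by the von Mangoldt function.

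Vaughan's identity and a dyadic decomposition now give a sum
$$
\sum_{m\asymp N_1,\ l\asymp N_2,\ ml\in\mathcal P'}a_mb_l\,e(\gamma m^2l^2+\kappa ml)
$$
of modulus $\gg BK^{-O(1)}$. Here $\mathcal P'$ is an interval and the coefficients have mean square $\ll\LL^{O(1)}$, so that $BK^{-O(1)}\ll N_1N_2\ll B$. Moreover either $N_1,N_2\gg B^{1/3}$, or $N_1\ll B^{2/3}$ and $b_l=1$.

Suppose that $N_1$ and $N_2$ exceed a large fixed power of $K$. We remove the condition $ml\in\mathcal P'$ by Perron's formula and apply Cauchy's inequality twice. This gives a large unweighted sum with the phase
$$
\gamma(m^2-m'^2)(l^2-l'^2)+\kappa(m-m')(l-l').
$$
The coefficients of $m^2l^2$ and $ml$ give the result. In the remaining case $b_l=1$ and $N_1\ll K^{O(1)}$. We then fix $m$ and apply Weyl's inequality in $l$.
\end{proof}

Fix a box $\mathfrak B\subset(0,1)^J$. For an integer vector $x_I\in[1,B]^I$ put
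$$
\mathcal S(\alpha,\beta)=\sum_{x_J\in B\mathfrak B}e\big(\alpha\cdot Q(x)+\beta\cdot w(x_J)\big)\prod_{j\in J}\theta(x_j).
$$
Let $\mathfrak M(P)$ be the set of $(\alpha,\beta)\in(\R/\Z)^{r+t}$ such that $\|q\alpha\|\le PB^{-2}$ and $\|q\beta\|\le PB^{-1}$ for some $1\le q\le P$. Put $E=2(r+t)+2$.

\begin{lemma}\label{lem:weyl}
There is a constant $A_0$ such that, for large $B$ and $\LL^{A_0}\le P\le B$, we have $|\mathcal S(\alpha,\beta)|\le B^NP^{-E}$ outside $\mathfrak M(P)$. This holds uniformly in $x_I$.
\end{lemma}

\begin{proof}
Let $D=c_0(r+t)^2$, where $c_0$ is a large absolute integer. Take $c=32c_0$ and $A_0=7ND$, and write $P=H^D$. Then $H\ge\LL^{7N}$ and $P^{-E}\ge H^{-R/8}$. We assume $|\mathcal S|\ge B^NH^{-R/8}$ and show that $(\alpha,\beta)\in\mathfrak M(P)$.

We first find a positive integer $q\ll H^r$ such that
\begin{equation}\label{first}
\|q\alpha_i\|\ll H^rB^{-2}\qquad(r'<i\le r).
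\end{equation}
If $r'=r$ we take $q=1$. Otherwise put $A=\sum_{i>r'}\alpha_iA_i$, and let $\mathcal N(Z)$ count the pairs $(h',h'')\in\Z^{J_1}\times\Z^{J_2}$ with
$$
|h'|,|h''|<Z,\qquad \|A^Th'\|,\|Ah''\|<ZB^{-2}.
$$
Cauchy's inequality in $x_{J_1}$ gives
$$
|\mathcal S|^2\ll B^N\LL^{2N}\sum_{|h''|<B}\ \prod_{j\in J_1}\min\big(B,\|(Ah'')_j\|^{-1}\big).
$$
By the box argument of \cite[Lemma 13.2]{Da}, the last sum is $\ll(B\LL)^{|J_1|}$ times the number of $|h''|<B$ with $\|Ah''\|<1/B$. Multiplying by the same bound with $J_1$ and $J_2$ exchanged, we get $|\mathcal S|^4\ll B^{3N}\LL^{6N}\mathcal N(B)$. The linear system defining $\mathcal N$ is symmetric, so Davenport's shrinking lemma \cite[Lemma 12.6]{Da} gives
$$
\mathcal N(H)\gg(H/B)^N\mathcal N(B)\gg H^{N-R/2}\LL^{-6N}.
$$
By (c), the vectors $A_ih''$ $(i>r')$ are dependent only on a variety of codimension at least $R-r$. This variety contributes $O(H^{N-R+r})$, which is smaller. So the vectors are independent for some $h''$ counted by $\mathcal N(H)$. Let $q$ be the modulus of a non-zero maximal minor of the matrix they form. Cramer's rule gives \eqref{first}.

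The remaining part of the phase is, up to a constant, $\sum_{j\in J}(\gamma_jx_j^2+\kappa_jx_j)$. Here the $\gamma_j$ are fixed integral linear forms in $\alpha_1,\dots,\alpha_{r'}$, and the $\kappa_j$ are fixed integral linear forms in $\beta$. Split the range of each $x_j$ into $O(qH^r)$ progressions of difference $q$ and diameter at most $BH^{-r}$. On a product of such progressions, $e(\sum_{i>r'}\alpha_iQ_i)$ agrees with a smooth function whose derivatives of order $d$ are $O((H^r/B)^d)$. Partial summation gives
$$
|\mathcal S|\ll\prod_{j\in J}M_j,\qquad M_j=qH^r\max_{\mathcal P}\Big|\sum_{x\in\mathcal P}\theta(x)e(\gamma_jx^2+\kappa_jx)\Big|,
$$
where $\mathcal P\subset[1,B]$ runs over progressions of difference $q$ and diameter at most $BH^{-r}$.

Trivially $M_j\ll B\LL$. So fewer than $R$ indices have $M_j\le B/H$, since otherwise $|\mathcal S|\ll B^N\LL^NH^{-R}$. For every other index, Lemma~\ref{lem:vino} applies with $K\ll H^{2r+1}$. By (a) and (b), these other indices include $r'$ for which the forms $\gamma_j$ are independent, and $t$ for which the forms $\kappa_j$ are independent. We solve for $\alpha_1,\dots,\alpha_{r'}$ and $\beta$, and multiply the denominators together with $q$. This places $(\alpha,\beta)$ in $\mathfrak M(H^{O(r(r+t))})$, with an absolute constant in the exponent. This set lies in $\mathfrak M(P)$ when $c_0$ is large.
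\end{proof}

\subsection{Proof of Proposition~\ref{prop:fibre}}
Take $\mathfrak B$ centred at $(\xi_\infty)_J$, with sides shorter than $\varepsilon$, and write $v=(x_I,w^*)$. The weighted number of solutions is the integral of $\mathcal S(\alpha,\beta)e(-\alpha\cdot u-\beta\cdot w^*)$ over $(\R/\Z)^{r+t}$.

Put $P_0=\LL^{A_0}$. The set $\mathfrak M(P)$ has measure $\ll P^{r+t+1}B^{-2r-t}$. We apply Lemma~\ref{lem:weyl} for dyadic $P$ between $P_0$ and $B$, and for $P=B$. It shows that the complement of $\mathfrak M(P_0)$ contributes $O(B^{N-2r-t}/P_0)$.

For $q,|\gamma|,|\kappa|\le2P_0$, the Siegel--Walfisz theorem gives
\begin{equation}\label{major}
\mathcal S\Big(\frac aq+\frac\gamma{B^2},\frac bq+\frac\kappa B\Big)=B^N\mathcal G_q(a,b)\,\mathcal I(\gamma,\kappa)+O\big(B^N\exp(-\LL^{1/3})\big).
\end{equation}
Here $\mathcal G_q(a,b)$ is the mean of $e((a\cdot Q+b\cdot w)/q)$ over $x_J\in((\Z/q\Z)^\times)^J$, and
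$$
\mathcal I(\gamma,\kappa)=\int_{\mathfrak B}e\big(\gamma\cdot Q(x_I/B,z)+\kappa\cdot w(z)\big)\,dz.
$$
We claim that, uniformly in $x_I$ and for $\gcd(a,b,q)=1$,
$$
\mathcal G_q(a,b)\ll q^{-E},\qquad \mathcal I(\gamma,\kappa)\ll(1+|\gamma|+|\kappa|)^{-E}.
$$
To see this, choose an auxiliary value of $B$ for which $2P_0$ equals $q$, respectively $|(\gamma,\kappa)|$. In the first case reduce $x_I$ modulo $q$. In the second, choose $x_I$ so that $x_I/B$ is within $1/B$ of the given real parameter. The point $(a/q,b/q)$, respectively $(\gamma/B^2,\kappa/B)$, lies outside $\mathfrak M(P_0)$. Comparing \eqref{major} with Lemma~\ref{lem:weyl} proves the claim.

The singular series and integral therefore converge absolutely and uniformly. The weighted number of solutions is
$$
B^{N-2r-t}\Big(\sigma_\infty\prod_p\sigma_p+o(1)\Big),
$$
where $\sigma_p=1+O(p^{-3})$ uniformly in $(v,u)$. Choose $S_0$ so that $\prod_{p\notin S_0}\sigma_p\ge\frac12$ always.

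By Fourier inversion, $\sigma_p$ is the value at $(u,w^*)$ of the continuous density of the image under $(Q,w)$ of the Haar probability measure on $(\Z_p^\times)^J$. Likewise $\sigma_\infty$ is the value at $(u/B^2,w^*/B)$ of the continuous density of the image of Lebesgue measure on $\mathfrak B$. The maps in question are submersions at $\xi_p$ and $\xi_\infty$. The inverse function theorem, with $x_I$ or $x_I/B$ as a parameter, bounds the densities below near the limits in \eqref{limits}. Thus $\sigma_\infty\gg1$ and $\sigma_p\gg1$ for $p\in S_0$, and the proposition follows. \qed

\section{Homogeneous congruences in primes}\label{sec4}

By a \emph{window} we mean a set $\{v\in\Z:|v-Ba|<\eta B,\ v\equiv b\ (\mathrm{mod}\ M)\}$, where $0<\eta<a$ and the coprime integers $b,M$ are fixed.

\begin{proposition}\label{prop:cong}
Let $F\in\Z[z_1,\dots,z_m]$ be an absolutely irreducible form of degree at least $2$ which involves every variable. Let each of $\mathcal A_1,\dots,\mathcal A_{m-1}$ be the set of primes in some window, and fix $K>1$. Then all but $O(B^{1/2})$ primes $p\in[B/K,KB]$ have the following property. For every set $\mathcal A_m\subset[1,KB]$ of at least $B\LL^{-4}$ integers, the congruence $F\equiv0\pmod p$ has a solution in $\mathcal A_1\times\dots\times\mathcal A_m$.
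\end{proposition}

Note that $m\ge3$. The proof applies Cauchy's inequality twice and then distinguishes cases by the rank of a Jacobian. This dichotomy is modelled on work on the Elekes--Szab\'o problem \cite{ES,RSZ} and on Tao's treatment of expanding polynomials \cite{Ta}.

\subsection{Multiplicative characters}
Let $j<m$. The large sieve, applied to the square of a character sum, gives
$$
\sum_{p\le KB}\ \sum_{\chi\ne1\ (\mathrm{mod}\ p)}\Big|\sum_{v\in\mathcal A_j}\chi(v)\Big|^4\ll B^2|\mathcal A_j|^2.
$$
So the inner sum exceeds $|\mathcal A_j|B^{-1/10}$ for only $O(B^{2/5}\LL^2)$ pairs $(p,\chi)$. We discard these primes and fix any remaining $p$.

Delete the $O(1)$ multiples of $p$ from each $\mathcal A_j$. On $\Gamma=\F_p^\times$ put
$$
f_j(z)=\frac{p-1}{|\mathcal A_j|}\,\#\{v\in\mathcal A_j:v\equiv z\ (\mathrm{mod}\ p)\},\qquad \widehat f(\chi)=\E\,f\overline\chi.
$$
Then $0\le f_j\ll\LL^4$ and $\E f_j=1$ for all $j$, and
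\begin{equation}\label{unif}
\widehat f_j(\chi)\ll B^{-1/10}\qquad(\chi\ne1,\ j<m).
\end{equation}

\begin{lemma}\label{lem:scale}
Let $l\ge2$, and let $W:\Gamma^l\to\C$ satisfy $W(tz)=W(z)$ for all $t\in\Gamma$. For all $f:\Gamma\to\C$ and $\Psi:\Gamma^{l-1}\to\C$ we have
$$
\big|\E\,W(z)f(z_1)\Psi(z_2,\dots,z_l)\big|\le(\E|W|^2)^{1/2}(\E|\Psi|^2)^{1/2}\max_\chi|\widehat f(\chi)|.
$$
\end{lemma}

\begin{proof}
Put $W_\chi(z')=\E_{z_1}W(z_1,z')\chi(z_1)$. Since $W_\chi(tz')=\chi(t)W_\chi(z')$, these functions are pairwise orthogonal. By Parseval's identity their mean squares add up to $\E|W|^2$. Now write $\E_{z_1}W(z_1,z')f(z_1)=\sum_\chi\widehat f(\chi)W_\chi(z')$ and apply Cauchy's inequality.
\end{proof}

Write $F_j=\partial F/\partial z_j$. Let $Z$ be the part of the hypersurface $F=0$ on which all the $z_j$ and all the $F_j$ are non-zero. It is absolutely irreducible of dimension $m-1$, and invariant under scaling.

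For $2\le i\le m$, write a point of $Z$ as $(z_1,x,\mathbf y)$, where $x=z_i$ and $\mathbf y$ lists the other $m-2$ coordinates. Let $\Xi_i$ be the variety of tuples $(x_0,x_1,\mathbf y_0,\mathbf y_1,(\zeta_{\mu\nu}))$ such that
$$
(\zeta_{\mu\nu},x_\mu,\mathbf y_\nu)\in Z\qquad(\mu,\nu\in\{0,1\}).
$$
It is smooth of dimension $2m-2$, with local coordinates $x_0,x_1,\mathbf y_0,\mathbf y_1$. Call $i$ \emph{good} if the map $\psi=(\zeta_{\mu\nu}):\Xi_i\to\mathbb A^4$ is a submersion on a dense open subset.

\subsection{The case of a good index}
We show that
$$
T=p^{1-m}\sum_{z\in Z(\F_p)}\prod_jf_j(z_j)
$$
equals $1+o(1)$. Write $f_1=1+f$.

Let $W(z_2,\dots,z_m)$ be the number of points of $Z(\F_p)$ above $(z_2,\dots,z_m)$. It is bounded and invariant under scaling. The term $1$ contributes $(1-1/p)^{m-1}\,\E\,Wf_2\cdots f_m$ to $T$. By Lemma~\ref{lem:scale} and \eqref{unif}, we can replace $f_2,\dots,f_{m-1}$ by $1$ in turn, with error $o(1)$. By scale invariance $\E\,Wf_m=\E\,W$, and this is $1+o(1)$ by the Lang--Weil estimate.

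Let $T'$ be the contribution of $f$, and let $i$ be good. Cauchy's inequality in $x$ and then in $\mathbf y$ gives
$$
|T'|^4\ll\LL^{O(1)}p^{2-2m}\Big|\sum_{\Xi_i(\F_p)}\ \prod_{\mu,\nu}f(\zeta_{\mu\nu})\Big|.
$$
For large $p$ there are only $O(p^{2m-3})$ points at which $\psi$ is not a submersion. On the complement, the fibres of $\psi$ have dimension $2m-6$ and bounded degree. Let $p^{2m-6}W'(\zeta)$ be the number of $\F_p$-points in such a fibre. Then $W'$ is bounded and invariant under scaling. Lemma~\ref{lem:scale}, with $l=4$, gives $|T'|^4\ll\LL^{O(1)}B^{-1/10}$. Hence $T>0$.

\subsection{The shape of $F$ when no index is good}
We first work over $\C$. Fix $i\ge2$. On some open subset of $\Xi_i(\C)$, each $\zeta_{\mu\nu}$ is a holomorphic function of $(x_\mu,\mathbf y_\nu)$, and at every point there is a non-trivial relation $\sum c_{\mu\nu}\,d\zeta_{\mu\nu}=0$. Put
$$
c'_{\mu\nu}=c_{\mu\nu}\,\partial_x\zeta_{\mu\nu},\qquad \Omega_{\mu\nu}=\nabla_{\mathbf y}\zeta_{\mu\nu}/\partial_x\zeta_{\mu\nu}.
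$$
The entries of $\Omega_{\mu\nu}$ are the non-zero values of $F_j/F_i$ $(j\ne1,i)$ at the corresponding point of $Z$. The relation says that
$$
c'_{\mu0}+c'_{\mu1}=0,\qquad c'_{0\nu}\Omega_{0\nu}+c'_{1\nu}\Omega_{1\nu}=0.
$$
Thus no $c'_{\mu\nu}$ vanishes, and $\Omega_{00}=\rho\,\Omega_{10}$ and $\Omega_{01}=\rho\,\Omega_{11}$ with the same scalar $\rho$. Fix $x_1$ and $\mathbf y_1$. The second equation shows that $\rho$ depends only on $x_0$. The first then shows that $\Omega_{00}$ is a scalar function of $x_0$ times a vector function of $\mathbf y_0$.

Use $z_2,\dots,z_m$ as local coordinates on $Z$, with derivations $D_2,\dots,D_m$. We have shown that
$$
\sigma_i=D_i\log(F_j/F_i)\qquad(j\ne1,i)
$$
does not depend on $j$, and that $D_l\sigma_i=0$ for $l\ne i$. These are identities between rational functions, so they hold on all of $Z$, and they hold for every $i\ge2$.

For distinct $i,j,l\ge2$ we get $D_l\log(F_j/F_i)=\sigma_l-\sigma_l=0$. Since $F_j/F_i$ has degree zero, Euler's relation gives $z_i\sigma_i=z_j\sigma_j$. This function is killed by every $D_l$, so it is a constant, say $1-\lambda$. With $\tau_j=z_jF_j/(z_2F_2)$ we obtain
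\begin{equation}\label{tau}
d\log\tau_j=\lambda\,d\log(z_j/z_2)
\end{equation}
for $j\ge2$. On $Z$ we have $\sum_{j\ge1}\tau_j=0$ and $\sum_{j\ge1}\tau_j\,d\log(z_j/z_2)=0$. Differentiating the first identity and using the second, we see that \eqref{tau} also holds for $j=1$. Taking residues along a zero of $z_3/z_2$ on a normal projective model shows that $\lambda\in\Q$.

Suppose that $\lambda=0$. The $\tau_j$ are then constants, and they are rational since $Z$ is defined over $\Q$. Let $n_1,\dots,n_m$ be coprime integers proportional to them. These are non-zero and have sum $0$, and $\prod z_j^{n_j}$ equals a constant $\kappa\in\Q^\times$ on $Z$. This equation defines an irreducible hypersurface in the torus. Hence
\begin{equation}\label{binomial}
\prod_jz_j^{n_j}=\kappa\quad\Longrightarrow\quad F(z)=0.
\end{equation}

Suppose that $\lambda=a/b\ne0$ in lowest terms, with $b\ge1$. Then $\tau_j^b(z_j/z_2)^{-a}$ is a non-zero rational constant. Choose integers with $aa'+bb'=1$ and put $t_j=\tau_j^{a'}(z_j/z_2)^{b'}$. Then $z_j/z_2=e_jt_j^b$ and $\tau_j=d_jt_j^a$ for some constants $d_j,e_j\in\Q^\times$. So $Z$ lies in the image under $t\mapsto(e_jt_j^b)$ of the hypersurface $\sum d_jt_j^a=0$ in the torus. That hypersurface is irreducible because $m\ge3$. Comparing dimensions gives
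\begin{equation}\label{fermat}
\sum_jd_jt_j^a=0\quad\Longrightarrow\quad F(e_1t_1^b,\dots,e_mt_m^b)=0.
\end{equation}
Also $(a,b)\ne(1,1)$, since $F$ is not linear.

Both \eqref{binomial} and \eqref{fermat} express divisibilities of Laurent polynomials over $\Q$. They therefore hold on $\Gamma^m$ for large $p$.

\subsection{Completion of the proof of Proposition~\ref{prop:cong}}
In case \eqref{binomial}, the weighted number of solutions of $\prod z_j^{n_j}=\kappa$ is a positive multiple of
$$
\sum_\chi\chi(\kappa)\prod_j\widehat f_j(\chi^{n_j}).
$$
The trivial character contributes $1$. Since $\gcd(n_1,\dots,n_{m-1})=1$, every other $\chi$ has $\chi^{n_j}\ne1$ for some $j<m$. We bound that factor by \eqref{unif}, two other factors by Cauchy's inequality and Parseval's identity, and the rest by $1$. The sum is $1+O(\LL^{O(1)}B^{-1/10})$, so a solution exists.

In case \eqref{fermat} we use a theorem of Fouvry, Kowalski and Michel \cite[Theorem 1.5]{FKM}. Let $\mathcal K$ be the trace function of a geometrically irreducible middle-extension sheaf of weight $0$ on the affine line over $\F_p$, with bounded conductor. Suppose that the sheaf is not geometrically the tensor product of a Kummer sheaf and the sheaf of an additive character. Then
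\begin{equation}\label{fkm}
\sum_{v\le V,\ v\text{ prime}}\mathcal K(v)\ll V(1+p/V)^{1/12}p^{-1/49}.
\end{equation}

By averaging, choose $s\in\Gamma$ with $\E_tf_m(se_mt^b)\ge1$. Put
$$
g_j(h)=\E_{t\in\Gamma}f_j(se_jt^b)\,e(hd_jt^a/p)\qquad(h\in\F_p).
$$
By \eqref{fermat} and homogeneity, it suffices to show that $\sum_h\prod_jg_j(h)>0$. For $j<m$ we have $g_j(0)=1+o(1)$ by \eqref{unif}. So the term $h=0$ is at least $1-o(1)$.

Let $h\ne0$. Then $g_1(h)$ is the mean over $v\in\mathcal A_1$ of
$$
\mathcal K_h(v)=\sum_{t\in\Gamma,\ se_1t^b=v}e(hd_1t^a/p).
$$
This is the trace function of the direct image of an Artin--Schreier sheaf under a cyclic cover of degree $b$. The sheaf has rank $b$ and bounded conductor. It is geometrically irreducible, because $\gcd(a,b)=1$ makes the $b$ conjugates of the Artin--Schreier sheaf distinct. If $b=1$ then $a\notin\{0,1\}$. Hence \eqref{fkm} applies to $\mathcal K_h(v)e(h'v/p)$ for every integer $h'$.

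We detect the congruence in the window by characters $e(lv/M)$, write $l/M=h'/p+O(1/p)$, and use partial summation. This gives $g_1(h)\ll B^{-1/50}$. For all $j$ we have $g_j\ll\LL^4$ and $\sum_h|g_j(h)|^2\ll\LL^8$. As $m\ge3$, the terms with $h\ne0$ contribute $o(1)$. \qed

\section{Proof of Theorem~\ref{thm2}}\label{sec5}

Number the variables so that $y=c_1v_1+\dots+c_sv_s$ with $c_1\cdots c_s\ne0$. The hypothesis on $F$ forces $k\ge4$.

We are free to strengthen the conditions \eqref{window}. So we may assume that $\eta<\min a_j$, that $y(a)y(b)\ne0$, and that every prime of $S$ divides $M$. Let $g$ be the $S$-part of $y(b)$, taken with the sign of $y(a)$. We may assume that $g\prod_{p\in S}p$ divides $M$. Then $y(v)/g$ is an integer with no prime factor in $S$ whenever $v\equiv b\pmod M$.

Finally we take $\eta$ so small that, on the box $|v-Ba|<\eta B$, the form $y$ and each coordinate vary by less than $By(a)/2g$. In particular $y(v)/g>By(a)/2g$ on the box. Let $\mathcal W_j$ be the window for $v_j$ given by \eqref{window}, and let $\mathcal A_j$ be its set of primes.

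\subsection{The case $s\le2$}
Eliminate $v_1$ from $F$ by means of $y=0$, and clear denominators. This gives an absolutely irreducible form $F_0(v_2,\dots,v_k)$. A large prime dividing $y(v)$ and $F_0(v)$ also divides $F(v)$. We shall apply Proposition~\ref{prop:cong} to $F_0$, in the variables that it involves.

If $s=1$, choose $v_1=p\in\mathcal A_1$ outside the exceptional set of that proposition. The proposition supplies the other coordinates.

If $s=2$, there are $\gg B^2\LL^{-3}$ pairs $(v_1,v_2)\in\mathcal A_1\times\mathcal A_2$ for which $p=y(v)/g$ is prime. Indeed, this is a system of three affine forms in two variables with pairwise independent linear parts and no local obstruction. So Vinogradov's method applies; see \cite{GT1}. The exceptional primes $p$ account for $O(B^{3/2})$ pairs. The primes $p$ which arise from fewer than $B\LL^{-4}$ pairs account for $O(B^2\LL^{-4})$. So some non-exceptional $p$ arises from at least $B\LL^{-4}$ values of $v_2$. If $F_0$ involves $v_2$, we take these values as the arbitrary set in Proposition~\ref{prop:cong}. Otherwise we choose any one of them. In both cases we obtain $v$ with $y(v)=gp$ and $p\mid F(v)$.

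\subsection{A lattice of solutions}
From now on $s\ge3$. Let $V$ be the cone $y=F=0$. It is absolutely irreducible of dimension $k-2$, and it lies in no hyperplane other than $y=0$. Hence no coordinate vanishes on $V$, and no ratio $v_i/v_j$ with $i\ne j$ is constant on $V$. So on a dense open subset of $V$ the points are smooth, the coordinates are non-zero, and all the differentials $d\log(v_i/v_j)$ are non-zero.

Let $A$ be a large constant and fix a prime $\ell\in[\LL^A,2\LL^A]$. By the Lang--Weil estimate and Hensel's lemma, this open subset has a point $\mathbf R$ modulo $\ell^2$. Since $\ell>k^2$, there is a tangent vector $\mathbf T$ at $\mathbf R$ modulo $\ell$ on which none of the differentials vanishes. Thus
\begin{equation}\label{distinct}
\text{the ratios $T_j/R_j$ are distinct modulo $\ell$.}
\end{equation}

Let $\mathcal M$ be the set of integers $m$ with $|g\ell^2m-By(a)|\le\eta B/2$. Call a prime $p\in\mathcal M$ \emph{admissible} if $\ell^2p\equiv y(b)/g\pmod{Mc_1}$. The admissible primes have density $\gg1/\LL$ in $\mathcal M$. Take one, and put $q=\ell^2p\asymp B$.

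Let $H=\{v\in\Z^k:y(v)=0\}$, and fix a norm on its dual lattice $H^*$. The set $V(\F_p)$ has $\gg p^{k-2}$ points, and a non-zero linear form on $H/pH$ vanishes at $O(p^{k-3})$ of them. There are $O(p^{1-1/k})$ elements of $H^*$ of norm at most $p^{1/k}$. So there is $\mathbf P\in V(\F_p)$ with non-zero coordinates such that
\begin{equation}\label{norel}
\phi(\mathbf P)\ne0\quad\text{for all $\phi\in H^*$ with $0<|\phi|\le p^{1/k}$.}
\end{equation}

Let $\mathfrak L$ be the lattice of $v\in\Z^k$ such that, for some integers $\tau,\tau',\tau''$,
$$
v\equiv\tau\mathbf P\pmod p,\qquad v\equiv\tau'\mathbf R+\ell\tau''\mathbf T\pmod{\ell^2}.
$$
The group $\mathfrak L/q\Z^k$ has order $\ell q$. By homogeneity and Taylor's formula, $q$ divides $y(v)$ and $F(v)$ for every $v\in\mathfrak L$. The value $gq$ is taken by $y$ on the box, and $y$ varies there by less than $q$. So every $v\in\mathfrak L$ in the box has $y(v)=gq$. For a function $f$ on $\Z$ put
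$$
\mathcal N(f)=\sum_{v\in\mathfrak L}\ \prod_{j=1}^kf(v_j)1_{\mathcal W_j}(v_j).
$$
It suffices to show that $\mathcal N(\theta)>0$ for some admissible $p$.

Take $B_1\asymp B$ so that all the windows lie in $[1,B_1]$, and put $Y=\exp((\log B_1)^{1/10})$. The letter $\varpi$ will denote a prime. Put $\nu(x)=\prod_{\varpi<Y}(1-1/\varpi)^{-1}$ if $x$ has no prime factor below $Y$, and $\nu(x)=0$ otherwise.

\subsection{A lower bound for $\mathcal N(\nu)$}

\begin{lemma}\label{lem:sieve}
For every admissible $p$ we have $\mathcal N(\nu)\gg\ell q$.
\end{lemma}

\begin{proof}
Choose $v\equiv0\pmod q$ with $v\equiv b\pmod{Mc_1}$. Then $y(v)\equiv gq\pmod{Mc_1q}$, so we can make $y(v)=gq$ by adding a multiple of $Mq$ to $v_1$. Hence the $v\in\mathfrak L$ with $v\equiv b\pmod M$ and $y(v)=gq$ form a coset of the lattice $\mathfrak L_0=M(\mathfrak L\cap H)$. This lattice has index $\asymp q^{k-1}/(\ell q)$ in $H$.

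Let $\mathfrak L_1$ be the set of $v\in H$ which are multiples of $\mathbf P$ modulo $p$. Its dual lattice is $p^{-1}\{\phi\in H^*:\phi(\mathbf P)=0\}$. By \eqref{norel} and Mahler's transference theorem, all successive minima of $\mathfrak L_1$ are $O(p^{1-1/k})$. Since $\mathfrak L_0\supset M\ell^2\mathfrak L_1$, the lattice $\mathfrak L_0$ has a basis of vectors of length $O(B^{1-\delta})$, where $\delta=1/(2k)$.

The section $y=gq$ of the box is convex and contains a $(k-1)$-dimensional ball of radius $\gg B$. Let $d\le B^{\delta/3}$ be square-free. We count the points of our coset in this section, splitting them into classes modulo $d\mathfrak L_0$. The number of them with $d\mid v_1\cdots v_k$ is
$$
\omega(d)\mathcal X+O(d\mathcal XB^{-\delta}),
$$
where $\mathcal X\asymp\ell q$ and $\omega$ is multiplicative.

We have $\omega(\varpi)=0$ for $\varpi\in S$, and $\omega(\ell)=1/\ell$. For any other $\varpi<Y$, the vector $v$ is equidistributed on the hyperplane $y=gq$ modulo $\varpi$. No coordinate is constant on this hyperplane, so $\omega(\varpi)\le k/\varpi<\frac12$. By the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}, there are $\gg\mathcal X(\log Y)^{-k}$ points whose coordinates have no prime factor below $Y$. Each has weight $\gg(\log Y)^k$ in $\mathcal N(\nu)$.
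\end{proof}

\subsection{Comparison of $\mathcal N(\theta)$ with $\mathcal N(\nu)$}
We need two facts about Gowers norms. The first is the generalized von Neumann inequality. Let $\phi_1,\dots,\phi_l$ be pairwise independent binary linear forms over a finite prime field $\F$, and let $h_j:\F\to\C$ be bounded by $1$. Then
\begin{equation}\label{gvn}
\Big|\E_{\F^2}\prod_jh_j\circ\phi_j\Big|\le\min_j\|h_j\|_{U^{l-1}(\F)}.
\end{equation}
The second is due to Leng \cite[\S5]{Le}, building on Tao and Ter\"av\"ainen \cite{TT}. For all fixed $d\ge2$ and $A'>0$, the von Mangoldt function satisfies
\begin{equation}\label{leng}
\|\Lambda-\nu\|_{U^d[B_1]}\ll\LL^{-A'}.
\end{equation}
At this precision the Siegel zero correction of those papers is absorbed by Siegel's theorem. We may replace $\Lambda$ by $\theta$, since they differ at only $O(B^{1/2})$ integers up to $B_1$.

We pass from \eqref{leng} to norms on short progressions by averaging over the common difference, in the spirit of \cite{TZ}.

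\begin{lemma}\label{lem:compare}
If $A$ is large enough in terms of $k$, then $\mathcal N(\theta)-\mathcal N(\nu)\ll\ell q/\LL$ for some admissible $p$.
\end{lemma}

\begin{proof}
In this proof the exponents $O(1)$ depend only on $k$. Put $d=k-1$ and $f_j=(\theta-\nu)1_{\mathcal W_j}$. For $m\in\mathcal M$ each window has diameter less than $\ell^2m$. So $f_j$ defines a function $\widetilde f_j$ on $\Z/\ell^2m\Z$. Put
$$
U_j(m)=\E_{x\ (\mathrm{mod}\ \ell^2m)}\big\|h\mapsto\widetilde f_j(x+\ell mh)\big\|_{U^d(\F_\ell)}^{2^d}\ge0.
$$

By telescoping, $\mathcal N(\theta)-\mathcal N(\nu)$ is a sum of $k$ terms
$$
\ell q\;\E_{v\in\mathfrak L/q\Z^k}\prod_ih_i(v_i),
$$
where all $h_i\ll\LL$, and $h_j=\widetilde f_j$ in the $j$th term. We translate $v$ by $\ell p(\alpha\mathbf R+\beta\mathbf T)\in\mathfrak L$ and average over $\alpha,\beta\in\F_\ell$. By \eqref{distinct}, the forms $\alpha R_i+\beta T_i$ are pairwise independent. Each $v_j$ is equidistributed modulo $q$. So \eqref{gvn} and H\"older's inequality give
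\begin{equation}\label{diff}
\mathcal N(\theta)-\mathcal N(\nu)\ll\ell q\,\LL^k\sum_jU_j(p)^{1/2^d}.
\end{equation}

Unfolding the definition, we have
$$
U_j(m)=\frac1{\ell^{d+2}m}\sum_{(n_\omega)}\ \sum_{x\in\Z}\ \prod_{\omega\in\{0,1\}^d}f_j(x+\ell mn_\omega).
$$
Here $(n_\omega)$ runs over the integer tuples with $n_0=0$ and $|n_\omega|<\ell$ for which there is $\mathbf h\in\F_\ell^d$ with $n_\omega\equiv\omega\cdot\mathbf h\pmod\ell$ for all $\omega$. There are $O(\ell^d)$ such tuples. Only $O(\ell^{d-1})$ of them have two equal entries, and these contribute $O(\LL^{O(1)}/\ell)$.

For each remaining tuple we sum over all $m\in\mathcal M$. We embed the sum in a prime field $\F$ of size $\asymp B$, large enough to prevent wrapping around. The $2^d+1$ forms $m$ and $x+\ell n_\omega m$ are pairwise independent over $\F$. Hence \eqref{gvn} gives
$$
\sum_{m\in\mathcal M}\frac1m\sum_x\prod_\omega f_j(x+\ell mn_\omega)\ll\ell^2B\,\LL^{O(1)}\|f_j\|_{U^{2^d}(\F)}.
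$$
The Fourier coefficients of $1_{\mathcal W_j}$ on $\F$ have absolute sum $O(\LL)$. The Gowers norm is unchanged on multiplication by an additive character. So \eqref{leng} gives $\|f_j\|_{U^{2^d}(\F)}\ll\LL^{-3A}$. Since $|\mathcal M|\asymp B/\ell^2$, we obtain
$$
\E_{m\in\mathcal M}\sum_jU_j(m)\ll\LL^{O(1)}\big(\ell^{-1}+\ell^2\LL^{-3A}\big)\ll\LL^{O(1)-A}.
$$
The terms are non-negative, and the admissible primes have density $\gg1/\LL$. So $\sum_jU_j(p)\ll\LL^{O(1)-A}$ for one of them, and the lemma follows from \eqref{diff}.
\end{proof}

Lemmas~\ref{lem:sieve} and~\ref{lem:compare} give $\mathcal N(\theta)>0$. This completes the proof of Theorem~\ref{thm2}.

\section{Proof of Theorem~\ref{thm1}}\label{sec6}

When $r\ge2$, the following lemma takes the place of Theorem~\ref{thm2}.

\begin{lemma}\label{lem:coprime}
Let $2\in S$. Let $y_1,y_2$ be integral linear forms whose coefficient matrix has a $2\times2$ minor that is a unit of $\Z[1/S]$. Then the prime vectors $v$ with $y_1(v)$ and $y_2(v)$ coprime in $\Z[1/S]$ are $S$-dense.
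\end{lemma}

\begin{proof}
Shrink the box in \eqref{window} so that it lies in $(0,\infty)^k$ and $y_1\ne0$ on it. For $p\notin S$, the congruences $y_1\equiv y_2\equiv0\pmod p$ determine two coordinates modulo $p$ in terms of the others. Consider the proportion of prime vectors satisfying \eqref{window} for which these congruences hold. For $p\le\LL^3$ it is at most $(1+o(1))(p-1)^{-2}$, by the Siegel--Walfisz theorem. For $\LL^3<p\ll B$ it is trivially $O(\LL^2p^{-2})$, and for larger $p$ it is zero. Since $\sum_{p\ge3}(p-1)^{-2}<\frac12$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
If $C$ is reducible over $\C$, then it has a rational linear factor or is a product of three linear forms. In either case it is exceptional. So $X$ is absolutely irreducible.

Suppose that the prime points are dense. For each $p$ there is then a non-singular prime zero with no coordinate equal to $p$. This gives (L).

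Next we show that the last assertion of the theorem implies density. Otherwise let $\Phi\notin(C)$ be a polynomial of least degree which vanishes at all prime points of $X$. Its leading form vanishes at every non-singular zero $\xi\in(0,1)^n$. These zeros are Zariski dense in $X$, so $C$ divides the leading form. Subtracting a multiple of $C$ lowers the degree of $\Phi$, a contradiction.

It remains to prove the last assertion. Put $K_0=2\cdot10^6$.

Suppose first that $\cc(C)>K_0$. Yamagishi's theorem \cite[Theorem 1.2]{Y2} counts the zeros of $C$ with the weight $\prod\Lambda(x_j)$ and a smooth cut-off to a sufficiently small box around $B\xi$. Under (L), it shows that this count is asymptotic to a positive multiple of $B^{n-3}$. Proper prime powers are negligible. Indeed, fixing one coordinate lowers the codimension of the singular locus of the cubic part by at most $2$. Birch's form of Weyl's inequality \cite{Bi} does not depend on the terms of lower degree, so it leaves $O(B^{n-4+1/4})$ choices for the other coordinates. There are only $O(B^{1/2})$ proper prime powers up to $B$. Hence a prime zero exists in the box.

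Suppose now that $\cc(C)\le K_0$. Take $n_0$ from Proposition~\ref{prop:form}, with the constant $c$ of \S\ref{sec3}, and write a multiple of $C$ in the shape \eqref{form}.

If $r=1$, then the restriction of $G$ to $y_1=0$ is neither zero nor a product of linear forms, because $C$ is not exceptional. So it has exactly one absolutely irreducible factor of degree at least $2$, and this factor is defined over $\Q$. Thus
\begin{equation}\label{GF}
G=y_1G_1+FG_2,
\end{equation}
where $G_1,G_2$ are rational forms and $F$ is as in Theorem~\ref{thm2}.

Let $S$ be a finite set of primes containing $S_0$, the primes up to $2k$, and the prime factors of all non-zero minors of the coefficient matrix of the $y_i$. If $r=1$, let it also contain the primes in the denominators of $G_1$ and $G_2$.

Put $\xi_\infty=\xi$, and for $p\in S$ take a zero $\xi_p$ from (L). Every neighbourhood of a non-singular real or $p$-adic point is Zariski dense in $X$. After a small perturbation we may therefore assume that all these points are regular, and that no $y_i$ or $w_j$ vanishes at any of them.

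There are integers $g_1,\dots,g_k$, composed of primes in $S$, such that $v_j(\xi_\infty)/g_j>0$ and $v_j(\xi_p)/g_j\in\Z_p^\times$ for all $p\in S$. For the coordinates $x_I$ we have $g_j=1$. The substitution $v_j=g_jv_j'$ preserves the hypotheses of Theorem~\ref{thm2} and Lemma~\ref{lem:coprime}. We apply the former if $r=1$ and the latter if $r\ge2$, letting $\eta$ shrink and $M$ grow slowly with $B$. This gives, for all large $B$, a vector $v\in\Z^k$ whose part $x_I$ is prime. It has the limits in \eqref{limits} over $\R$ and over $\Z_p$ for all $p\in S$. If $r=1$, then $y_1(v)$ divides $G(v)$ in $\Z[1/S]$, by \eqref{GF}. If $r\ge2$, then $y_1(v)$ and $y_2(v)$ are coprime in $\Z[1/S]$.

We now solve
\begin{equation}\label{base}
y_1(v)u_1+\dots+y_r(v)u_r+G(v)=0.
\end{equation}
If $r=1$, this defines $u_1\in\Z[1/S]$. If $r\ge2$, first choose integers $u_3,\dots,u_r$ with the limits in \eqref{limits}, over $\R$ and for all $p\in S$. Then choose an integer $u_1$ with these limits such that \eqref{base} holds modulo the part of $y_2(v)$ prime to $S$. The Chinese remainder theorem allows this, because that modulus is $O(B)$ while $u_1$ may be moved by any amount $o(B^2)$. Now \eqref{base} defines $u_2\in\Z[1/S]$.

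The points $\xi_\infty$ and $\xi_p$ are zeros of $C$ at which no $y_i$ vanishes. So by continuity the coordinate of $u$ defined last also has the limits in \eqref{limits}. For large $B$ it therefore lies in $\Z_p$ for all $p\in S$, and hence is an integer.

Proposition~\ref{prop:fibre} now gives a prime vector $x$ with $v(x)=v$, $Q(x)=u$ and $|x-B\xi|<\varepsilon B$. By \eqref{form} and \eqref{base} we have $C(x)=0$.
\end{proof}

\end{document}
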